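# Arnold diffusion for the N-vortex problem via a superposition principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $N$-vortex problem exhibits Arnold diffusion. One vortex of a given system is replaced by a small cluster of three identical vortices, which moves near the separatrix of the three-vortex problem. If the strain acting on the cluster varies in modulus, the cluster can exchange energy with the rest of the system according to any prescribed, sufficiently slow schedule. The hypotheses are verified explicitly in two cases with three degrees of freedom. For five identical vortices in the plane, an arbitrarily tight vortex pair can open up to a definite size and close again infinitely often. For three identical vortices in a smooth bounded simply connected domain the drift is unbounded: unless the domain is a disc, every energy surface contains oscillatory solutions and solutions that collapse onto the boundary in infinite time, at distance of order $(\log t)/t$.

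## 1. Introduction and statement of results

Let $\Omega$ be either $\mathbb R^2$ or a bounded domain with $\mathcal C^\infty$ boundary. Point vortices with strengths $\Gamma_k\neq0$ and positions $z_k(t)\in\Omega$ move according to
$$\Gamma_k\dot z_k=J\nabla_{z_k}H(z),\qquad k=1,\dots,N,\tag{1.1}$$
where $J$ is the rotation by $-\pi/2$ and
$$H(z)=\sum_{j\ne k}\Gamma_j\Gamma_kG(z_j,z_k)-\sum_k\Gamma_k^2h(z_k).$$
Here $G(x,y)=-\frac1{2\pi}\log|x-y|-g(x,y)$ is the Dirichlet Green's function, $h(x)=g(x,x)$ is the Robin function, and $g=0$ if $\Omega=\mathbb R^2$. The phase space $\mathcal F_N(\Omega)$ consists of the $N$-tuples of distinct points of $\Omega$.

Many known solutions of (1.1) are superpositions. They consist of small clusters, each close to a solution of the whole-plane problem, whose centers move like a system with fewer vortices. This idea gives quasi-periodic solutions in the plane [18] and periodic solutions in general domains [3, 4, 5, 13], some of which are stable [14]. Along these solutions the clusters essentially keep their size, and the system of centers essentially keeps its energy.

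With two degrees of freedom, KAM tori can enforce this behaviour on open sets. With three or more they no longer separate the energy surface, and Arnold [2] predicted that such almost conserved quantities can drift. Three degrees of freedom first occur for $N=3$ in a general domain and, after reduction of the symmetries, for $N=5$ in the plane. Chaotic motion of four vortices in the plane has long been known [19, 22], and Arnold diffusion has been established in celestial mechanics [8]. We are not aware of an earlier proof of diffusion for point vortices. We obtain it in both minimal cases, for identical vortices and without any genericity assumption.

### 1.1 Statement of results part 1

Consider $m\ge1$ vortices at $v=(v^1,\dots,v^m)$ with strengths $\Gamma^1=3,\Gamma^2,\dots,\Gamma^m$ and Hamiltonian $\mathcal H$. With the Wirtinger derivative $\partial_x$, the *strain* acting on the first vortex is
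$$S(v)=\partial_x^2\Big(\sum_{k=2}^m\Gamma^kG(x,v^k)-3g(x,v^1)\Big)\Big|_{x=v^1}.$$
If $\Omega$ is bounded, let $\mathcal P=\mathcal F_m(\Omega)$. If $\Omega=\mathbb R^2$, assume that all $\Gamma^k$ are positive and let
$$\mathcal P=\Big\{v\in\mathcal F_m(\mathbb R^2):\ \sum\Gamma^kv^k=0,\ \sum\Gamma^k|v^k|^2=1\Big\}.$$
We make two assumptions.

* **(A1)** $K$ is a compact and relatively open subset of $\{v\in\mathcal P:E_1\le\mathcal H(v)\le E_2\}$, and $\mathcal H(K)=[E_1,E_2]$.
* **(A2)** $S$ has no zero in $K$, and $|S|$ is not constant along any solution of the $m$-vortex system in $K$.

We split the first vortex into three vortices of strength one. Thus $N=m+2$, the strengths are $1,1,1,\Gamma^2,\dots,\Gamma^m$, and $v=(\frac13(z_1+z_2+z_3),z_4,\dots,z_N)$.

**Theorem 1.1.** *Assume (A1) and (A2), and let $[E_1',E_2']\subset(E_1,E_2)$. There are $c,C,E_0>0$ with the following property. Let $E\ge E_0$, $\varepsilon=\exp(-\pi E/3)$, and let $e:\mathbb R\to[E_1',E_2']$ be any $\mathcal C^1$ function with*
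$$|\dot e|\le c\,\varepsilon^2/|\log\varepsilon|.$$
*Then (1.1) has a solution of energy $E$, defined on $\mathbb R$, such that for all $t$ and $1\le j<k\le3$*
$$|\mathcal H(v(t))-e(t)|\le C\varepsilon,\qquad \operatorname{dist}(v(t),K)\le C\varepsilon^2,\qquad C^{-1}\varepsilon\le|z_j(t)-z_k(t)|\le C\varepsilon .$$

So the energy of the system of centers drifts by an amount that does not depend on $\varepsilon$. In Section 6 we check the assumptions for an example in the plane and obtain the following.

**Corollary 1.2.** *Consider five vortices of strength one in $\mathbb R^2$, and put*
$$\mathcal R=\frac{|z_4-z_5|}{\big|\frac12(z_4+z_5)-\frac13(z_1+z_2+z_3)\big|}.$$
*For every $\delta>0$ there is a solution, defined on $\mathbb R$, with*
$$\liminf_{t\to\pm\infty}\mathcal R(t)<\delta,\qquad \limsup_{t\to\pm\infty}\mathcal R(t)>\tfrac25 .$$

By continuous dependence, any finite number of these transitions also occurs for every $N>5$, with the additional vortices placed far away.

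### 1.2 Statement of results part 2

Near the boundary of a domain the drift can be continued forever.

**Theorem 1.3.** *Let $\Omega$ be bounded, let $\Sigma$ be a component of $\partial\Omega$ that is not a circle, and consider three vortices of strength one. There are $c,C>0$, depending only on $\Omega$, with the following property. Let $E\in\mathbb R$, let $d:\mathbb R\to(0,c]$ be of class $\mathcal C^1$, and suppose that $\varepsilon(t)=e^{-\pi E/3}\sqrt{d(t)}$ satisfies*
$$\varepsilon\le c,\qquad |\dot d|\le c\,\varepsilon^2d/|\log\varepsilon| .$$
*Then (1.1) has a solution of energy $E$, defined on $\mathbb R$, such that for all $t$ and $j\neq k$*
$$|\operatorname{dist}(z_j,\Sigma)-d|\le C(\varepsilon+d)\,d,\qquad C^{-1}\varepsilon d\le|z_j-z_k|\le C\varepsilon d .$$

**Corollary 1.4.** *Let $\Omega$ be bounded and simply connected, and consider three vortices of strength one. If $\Omega$ is not a disc, then every energy surface contains*

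1. *a solution with $\operatorname{dist}(z_j(t),\partial\Omega)\asymp\dfrac{\log|t|}{|t|}$ and $|z_j(t)-z_k(t)|\asymp\Big(\dfrac{\log |t|}{|t|}\Big)^{3/2}$ as $t\to\pm\infty$;*
2. *a solution with $\liminf_{t\to\pm\infty}\operatorname{dist}(z_j,\partial\Omega)=0<\limsup_{t\to\pm\infty}\operatorname{dist}(z_j,\partial\Omega)$ for all $j$.*

*If $\Omega$ is a disc, then $\max_j\operatorname{dist}(z_j,\partial\Omega)$ is bounded away from zero along every solution.*

Finite time collisions of positive vortices with the boundary are studied in [10], where they are excluded in the disc and the half-plane. The collapse in Corollary 1.4 takes infinite time. For the dynamics of two vortices see [5, 11, 14].

**Remark 1.5.** The three vortices of the cluster have to be identical in our proof. We do not treat circular boundary components of multiply connected domains, and we make no claim about the measure of the set of drifting solutions.

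### 1.3 The mechanism

The collinear configuration of three identical vortices is a hyperbolic relative equilibrium. Up to relabelling it has a homoclinic loop [1, 20], which an external strain splits. There are two orientations relative to the strain in which the cluster returns to the collinear state after one excursion. During such an excursion $\mathcal H$ changes by a multiple of $\pm\varepsilon^4\frac d{dt}|S|$, and the orientation determines the sign. We choose the sign anew at each excursion.

Gaining energy by switching between hyperbolic motions of a fast subsystem is the idea behind Mather's acceleration theorem [6, 9] and the slow-fast results [7, 15]. Logarithmic waiting times near a separatrix are used for fast diffusion in [21]. These theorems require nondegeneracy conditions that must be verified in each application. Here this is possible because the relevant Melnikov integral reduces to a single residue. Theorem 1.3 also requires estimates that are uniform up to the collision with the boundary.

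Section 2 rescales the problem and computes the integral. Section 3 constructs the orbits. The theorems are proved in Sections 4 and 5, and Section 6 treats the planar example.

## 2. Ansatz and preliminaries

Identify $\mathbb R^2$ with $\mathbb C$, let $\omega=e^{2\pi i/3}$, and write
$$z_j=v^1+a\omega^j+b\omega^{2j},\qquad j=1,2,3 .$$
Then $\sum_j(z_j-v^1)^2=6ab$ and $\prod_{j<k\le 3}|z_j-z_k|^2=27|a^3-b^3|^2$. The functions $G$ and $g$ are harmonic in each variable, and $\sum_j(z_j-v^1)=0$. Taylor's formula therefore gives
$$\begin{aligned}2\pi H&=-\log\big(27|a^3-b^3|^2\big)+2\pi\mathcal H(v)-V(v,a,b),\\ V&=18\operatorname{Re}(\sigma(v)ab)+O(|a|^3+|b|^3),\qquad\sigma=-\tfrac{4\pi}3S,\end{aligned}\tag{2.1}$$
with $V$ smooth near $a=b=0$.

We replace $t$ by $t/3\pi$, which only changes constants. Then $\dot a=-i\partial_{\bar a}(2\pi H)$, and the same equation holds for $b$ and $v^1$. In particular $P=|a|^2+|b|^2$ satisfies
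$$\dot P=-\partial_\varphi V,\tag{2.2}$$
where $\partial_\varphi$ is the derivative along the rotations $(a,b)\mapsto e^{i\varphi}(a,b)$.

### 2.1 The isolated cluster

On $M=\{(\alpha,\beta)\in\mathbb C^2:|\alpha^3-\beta^3|^2=\frac12\}$ the whole-plane three-vortex problem is the vector field
$$X_0:\qquad\alpha'=6i\bar\alpha^2(\alpha^3-\beta^3),\qquad\beta'=-6i\bar\beta^2(\alpha^3-\beta^3).$$
Its time variable is denoted by $\tau$. From now on we identify points that differ by the cyclic relabelling $(\alpha,\beta)\mapsto(\omega\alpha,\omega^2\beta)$. The functions
$$I=|\alpha|^2+|\beta|^2,\qquad q=\alpha\beta,\qquad r=q+\tfrac i6\,I\,X_0q$$
are well defined on the quotient. The function $I$ is a first integral of $X_0$, and a rotation by $\varphi$ multiplies $q$ and $r$ by $e^{2i\varphi}$. The circle $\mathcal Z=\{\beta=-\alpha\}\subset M$ is the collinear relative equilibrium. On it $\alpha'=3i\alpha$, $I=1$ and $r=0$.

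**Lemma 2.1.** *Modulo rotations, $\mathcal Z$ is a nondegenerate critical point of $I$ and a saddle of $X_0$ with eigenvalues $\pm3\sqrt3$. One branch of its unstable manifold consists of homoclinic orbits. Along these orbits $dI\neq0$ and*
$$A:=\int_{-\infty}^\infty r\,d\tau\neq0 .$$

*Proof.* With $\beta=-\alpha e^{x+iy}$ we have on $M$
$$I^3=\frac{2\cosh^3x}{\cosh3x+\cos3y}=1-\tfrac34x^2+\tfrac94y^2+\dots,$$
so the critical point is nondegenerate.

On $\{I=1\}$ put $w=|\alpha|^2-|\beta|^2$, $\mu=w^2$ and $Z=\bar\alpha^3\beta^3$. Then
$$\operatorname{Re}Z=\frac{3\mu-1}8,\qquad |Z|^2=\frac{(1-\mu)^3}{64},\qquad w'=24\operatorname{Im}Z .$$
From these identities and the equations of motion we obtain
$$(w')^2=9w^2(3-6\mu-\mu^2),\qquad|q|^2=\frac{1-\mu}4,\qquad(\arg q)'=6+3\mu-\frac{6\mu}{1-\mu}.\tag{2.3}$$
The function $w$ is a coordinate on each of the two branches of $\{I=1\}$ through the saddle, and $w'/w$ has opposite signs on them. This gives the eigenvalues.

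Integrating the first equation in (2.3) along the unstable branch with $w>0$ yields
$$\mu=\Big(1+\tfrac2{\sqrt3}\cosh\xi\Big)^{-1},\qquad\xi=6\sqrt3\,\tau .$$
As $\tau\to\infty$ we get $\mu\to0$ and $Z\to-\frac18$, so the orbit returns to $\mathcal Z$. Critical points of $I$ on $M$ are relative equilibria, hence $dI\ne0$ along the orbit.

The other two equations in (2.3) are solved by
$$q=q_0\,e^{i\xi/\sqrt3}F(\xi),\qquad F(\xi)=\frac{e^\xi+i}{e^\xi+e^{i\pi/6}},\qquad|q_0|=\tfrac12 .$$
Indeed, $|F|^2=1-\mu$ and
$$\frac{d}{d\xi}\arg F=\frac1{4\cosh\xi+2\sqrt3}-\frac1{2\cosh\xi}.$$
It follows that
$$A=\frac{iq_0}6\int_{\mathbb R}e^{i\xi/\sqrt3}\,\frac{dF}{d\xi}\,d\xi .$$
The function $F$ is $2\pi i$-periodic. Its only singularity in the strip $0\le\operatorname{Im}\xi\le2\pi$ is a simple pole at $\xi_0=7\pi i/6$. Shifting the contour by $2\pi i$ gives
$$\big(1-e^{-2\pi/\sqrt3}\big)\int_{\mathbb R}e^{i\xi/\sqrt3}\,\frac{dF}{d\xi}\,d\xi=\frac{2\pi}{\sqrt3}\,e^{i\xi_0/\sqrt3}\operatorname{Res}_{\xi_0}F\neq0 .\qquad\square$$

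### 2.2 The rescaled system

Write $(a,b)=\ell(\alpha,\beta)$ with $\ell>0$ and $(\alpha,\beta)\in M$. By (2.1), the condition $H=E$ is equivalent to
$$\ell=\eta\,e^{-V/6},\qquad\text{where}\quad\eta^6=\tfrac2{27}\exp\big(2\pi(\mathcal H(v)-E)\big).\tag{2.4}$$
We regard $\eta$ as an independent variable. By the implicit function theorem, the first equation in (2.4) determines $\ell=\eta(1+O(\eta^2))$ as a smooth function of $(\alpha,\beta,v,\eta)$ near $\eta=0$. Let a prime denote the derivative with respect to the fast time $d\tau=dt/\ell^2$.

**Lemma 2.2.** *The equations of motion extend smoothly to $\eta=0$ and have the form*
$$\begin{gathered}(\alpha,\beta)'=X_0+O(\eta^2),\qquad v'=O(\eta^2),\qquad\eta'=O(\eta^3),\qquad t'=\chi=O(\eta^2),\\ I'=36\,\eta^2\operatorname{Im}(\sigma r)+O(\eta^3).\end{gathered}\tag{2.5}$$
*Here $O(\eta^k)$ stands for $\eta^k$ times a smooth function, and the vector field does not depend on $E$.*

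*Proof.* We have $\chi=\ell^2$, and $\ell\partial_{\bar a}V$ and $\ell\partial_{\bar b}V$ are $O(\eta^2)$. This gives the first relation. Moreover $\dot v$ differs from the $m$-vortex field by $O(\eta^2)$, so $\dot{\mathcal H}=O(\eta^2)$ and $(\log\eta)'=O(\eta^4)$.

Finally $V=18\eta^2\operatorname{Re}(\sigma q)+O(\eta^3)$ and $I=P/\ell^2$. By (2.2) and (2.4),
$$I'=\dot P+\tfrac13IV'+O(\eta^4)=36\eta^2\operatorname{Im}(\sigma q)+6\eta^2I\operatorname{Re}(\sigma X_0q)+O(\eta^3).$$
This is the last relation in (2.5). $\square$

## 3. Orbits along the separatrix

In this section we consider any system of the form (2.5) near $\{I=1\}\times B\times\{0\}$. The set $B$ of slow variables is a compact smooth domain in $\mathbb R^n$ or in a flat cylinder, and $\sigma:B\to\mathbb C\setminus\{0\}$ is smooth.

Let $\mathcal E$ be a set of pairs $(v,\eta)$ with $\eta>0$ that is preserved by the flow. In the applications it is an energy surface. We assume the following along solutions in $\mathcal E$, as long as $v\in B$, $\eta$ is small and $|I-1|\le\eta^{3/2}$.

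* **(B1)** $\chi>0$ and $\chi'=O(\eta^2\chi)$, and $\chi$ stays away from zero as long as $\eta$ does.
* **(B2)** There are a smooth $p:B\to\mathbb C$ and a function $Y=\log\eta+O(\eta)$ with $\dot Y=\eta^2\operatorname{Re}(p\sigma q)+O(\eta^3)$.
* **(B3)** The integral of $|\sigma\operatorname{Re}p|\,dt$ over any $t$-interval of length one is at least $c_1>0$.

**Proposition 3.1.** *There are $c_0,C_0,\eta_1>0$, depending only on the system (2.5), on $p$ and on the uniform bounds in (B1)–(B3), with the following property. Let $f:[t_0,\infty)\to(0,\eta_1]$ be of class $\mathcal C^1$ with*
$$|\dot f|\le c_0f^3/|\log f|,$$
*and let $(v_0,f(t_0))\in\mathcal E$. Suppose that*

* **(B4)** *solutions with $(v,\eta)=(v_0,f(t_0))$ at time $t_0$ remain in $B$ as long as $|I-1|\le\eta^{3/2}$ and $|\log(\eta/f)|\le\sqrt f$.*

*Then one of these solutions exists for all $t\ge t_0$ and satisfies $|I-1|\le\eta^{3/2}$ and $|\log(\eta/f)|\le C_0f$.*

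The proof uses a small constant $\delta>0$, and $\eta$ is taken small depending on $\delta$. Constants in terms $O(\delta)$ do not depend on $\delta$.

**Lemma 3.2.** *Near $\mathcal Z\times B\times\{0\}$ there are coordinates $(x,y,\varphi,v,\eta)$ of class $\mathcal C^8$, with $\varphi=\arg\alpha$, that have the following properties.*

*(a) The quantities $x'/x$, $y'/y$ and $\varphi'$ equal $3\sqrt3$, $-3\sqrt3$ and $3$ up to $O(|x|+|y|+\eta^2)$. Each of them is a function of $(x,y)$ plus $\eta^2$ times a $\mathcal C^1$ function. Moreover $r=O(|x|+|y|+\eta^2)$ and $I-1=O(|xy|+\eta^2)$.*

*(b) Near $y=\eta=0$, the flow along the homoclinic loop defines a map from $\{x=\delta\}$ to $\{y=\delta\}$. Its $x$-component is*
$$\bar x=b_0\,\eta^2\operatorname{Im}\big(\sigma(v)Ae^{2i\varphi}\big)+\eta^3R_1+yR_2,\tag{3.1}$$
*where $b_0\neq0$ and $R_1,R_2$ are of class $\mathcal C^1$. Here $A$ belongs to the homoclinic orbit through $(x,y,\varphi)=(\delta,0,0)$.*

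*Proof.* We use the persistence theorem of [12] and [17, Theorem 4.1]. It says that a compact $k$-normally hyperbolic invariant manifold persists under smooth, $\mathcal C^1$-small perturbations of the vector field. The perturbed manifold and its local stable and unstable manifolds are locally unique, of class $\mathcal C^k$, and $\mathcal C^1$-close to the unperturbed ones.

Let $(v,\eta)$ range over a torus. Extend the perturbation of $X_0$ smoothly in $v$, and cut it off outside $|\eta|\le\eta_0$. Its $\mathcal C^1$ norm is then $O(\eta_0)$. For $X_0$, the product of $\mathcal Z$ with the torus is $k$-normally hyperbolic for every $k$. We obtain invariant hypersurfaces $W^u$ and $W^s$ of class $\mathcal C^8$, which at $\eta=0$ coincide with the unperturbed ones $W^u_0$ and $W^s_0$.

Continue $W^u$ along a compact piece of the loop, write it as a graph over $W_0^u$, and expand
$$I|_{W^u}=1+\eta I_1+\eta^2I_2+O(\eta^3).$$
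By (2.5) we have $X_0I_1=0$. Also $I_1=0$ on $\mathcal Z$, because $dI=0$ there. Hence $I_1\equiv0$. Since $dI\neq0$ on $W_0^u\setminus\mathcal Z$, the graph is $O(\eta^2)$.

Consequently $I_2=0$ on $\mathcal Z$, and (2.5) gives $X_0I_2=36\operatorname{Im}(\sigma r)$. Therefore
$$I_2=36\operatorname{Im}\Big(\sigma\int_{-\infty}^0r\,d\tau\Big),$$
where the integral is taken along the unperturbed orbit of the base point. The same holds on $W^s$, with $-\int_0^\infty$ in place of $\int_{-\infty}^0$.

Choose rotation invariant coordinates $x_0,y_0$ near $\mathcal Z$ in which the loop leaves along the positive $x_0$-axis and returns along the positive $y_0$-axis. Subtracting the graph functions gives coordinates $x=x_0+O(\eta^2)$ and $y=y_0+O(\eta^2)$ with $W^s=\{x=0\}$ and $W^u=\{y=0\}$. Part (a) now follows from Lemma 2.1.

On the section $\{y=\delta\}$, the values of $I$ on $W^u$ and on $W^s$ differ by $36\eta^2\operatorname{Im}(\sigma Ae^{2i\varphi})+O(\eta^3)$. Since $\partial_xI\ne0$ there, we obtain (3.1). $\square$

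Collect the slow variables in $u=(v,t,\log\eta)$. By (2.5), $u'$ and its first derivatives with respect to $(x,y,\varphi,u)$ are $O(\eta^2)$.

We call a $\mathcal C^1$ arc in $\{x=\delta\}$ *admissible* if it is parametrized by $\varphi$ on an interval of length $2\pi$ and satisfies
$$|y|+\Big|\frac{dy}{d\varphi}\Big|\le\eta^3,\qquad\Big|\frac{du}{d\varphi}\Big|\le\eta .$$
In particular, $u$ is constant up to $O(\eta)$ on an admissible arc.

**Lemma 3.3.** *Let $\nu\in\{1,-1\}$. Every admissible arc contains a compact subarc whose image under the next return to $\{x=\delta\}$ is admissible. For each orbit starting on this subarc, the return time $\tau_*$ satisfies $\frac12|\log\eta|\le\tau_*\le2|\log\eta|$. Until the return one has $|I-1|\le\eta^{3/2}$, and*
$$\int_0^{\tau_*}|r|\,d\tau\le C,\qquad\int_0^{\tau_*}\sigma r\,d\tau=\nu|A\sigma|+O(\delta),\tag{3.2}$$
*with $C$ independent of $\delta$.*

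*Proof.* Let $\eta_*$ be the value of $\eta$ at the midpoint of the arc. Along the arc, (3.1) gives
$$\bar x=b_0\eta_*^2\operatorname{Im}(\sigma Ae^{2i\varphi})+O(\eta_*^3)$$
in the $\mathcal C^1$ sense, with $\sigma$ frozen at the midpoint. Choose a phase at which $\sigma Ae^{2i\varphi}=\nu|A\sigma|$ and which has distance at least one from the ends of the parameter interval. Within $O(\eta)$ of this phase there is a subarc on which $\bar x$ runs monotonically through $[\eta_*^5,\eta_*^4]$, with $|d\bar x/d\varphi|\asymp\eta^2$.

Parametrize this subarc by $T=\log(\delta/\bar x)$. Then $d\varphi/dT=O(\eta^2)$. Hence the $(\varphi,u)$-coordinates of its image in $\{y=\delta\}$ have $T$-derivative $O(\eta^2)$.

For the passage near $\mathcal Z$ we use $\vartheta=\log(x/\delta)\in[-T,0]$ as time. By Lemma 3.2(a),
$$\frac{dy}{d\vartheta}=-g_1y,\qquad\frac{d\varphi}{d\vartheta}=g_2,\qquad\frac{du}{d\vartheta}=O(\eta^2),$$
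where $g_1=1+O(\delta)$ and $g_2=3^{-1/2}+O(\delta)$. The $y$-derivatives of $g_1,g_2$ are bounded, and their $(\varphi,u)$-derivatives are $O(\eta^2)$. In particular $0<y\le\delta e^{-0.9(\vartheta+T)}$.

Let $Z=(Z_y,Z_\varphi,Z_u)$ be the derivative of the solution with respect to $T$ at fixed $\vartheta$. Its value at $\vartheta=-T$ is the vector field plus the $T$-derivative of the initial point. Thus
$$Z(-T)=\big(O(\delta),\ 3^{-1/2}+O(\delta),\ O(\eta^2)\big).$$
The variational equations are
$$\begin{aligned}\frac{dZ_y}{d\vartheta}&=-(1+O(\delta))Z_y+O(\eta^2y|Z|),\\ \frac{dZ_\varphi}{d\vartheta}&=O(|Z_y|)+O(\eta^2|Z|),\\ \frac{dZ_u}{d\vartheta}&=O(\eta^2|Z|).\end{aligned}$$
Since $\eta^2T\to0$, Gronwall's inequality shows that $Z$ stays bounded and that $|Z_y|\le C\delta e^{-0.8(\vartheta+T)}$. At $\vartheta=0$ we therefore have
$$|y|+|Z_y|=O(\eta^{3.2}),\qquad Z_\varphi=3^{-1/2}+O(\delta)\ge\tfrac12,\qquad Z_u=O(\eta^2|\log\eta|).$$
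The parameter $T$ ranges over an interval of length $|\log\eta_*|$. So the image contains an admissible arc, and we restrict to its preimage.

The bounds on $\tau_*$ follow from $4|\log\eta_*|\le T-\log\delta\le5|\log\eta_*|$. At the start $I-1=O(\eta^2)$, and $I'=O(\eta^2)$, which gives the bound on $I$.

During the passage near $\mathcal Z$, the integral of $|r|$ is $O(\delta)$ by Lemma 3.2(a). Between the two sections the orbit converges uniformly, as $\eta\to0$, to a piece of the homoclinic orbit with the chosen phase. The omitted tails of that orbit contribute $O(\delta)$ to $\int r\,d\tau$. Since $\sigma$ changes by $O(\eta^2|\log\eta|)$ during the return, (3.2) follows. $\square$

*Proof of Proposition 3.1.* Subtract $\frac16\eta^2\chi I\operatorname{Im}(p\sigma q)$ from $Y$. Then still $Y=\log\eta+O(\eta)$. By (B1), (B2) and the definition of $r$,
$$Y'=\eta^2\chi\,\big(\operatorname{Re}(p\sigma r)+O(\eta)\big).$$
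During one return, $v$, $\log\eta$ and $\log\chi$ change by $O(\eta^2|\log\eta|)$. By Lemma 3.3, the increments of $Y$ and $t$ over one return are
$$\Delta Y=\eta^2\chi\big(\nu|A\sigma|\operatorname{Re}p+O(\delta)\big),\qquad\tfrac13\chi|\log\eta|\le\Delta t\le3\chi|\log\eta| .\tag{3.3}$$

Put $D=Y-\log f(t)$. We start with the admissible arc given by $y=0$ and $u=(v_0,t_0,\log f(t_0))$, and apply Lemma 3.3 repeatedly. At each step we choose $\nu$ such that
$$\nu\,D\operatorname{Re}p\le0\quad\text{at the midpoint of the current arc.}$$
There is a constant $C_1$ such that $|D|\le C_1\eta$ on the first arc and $D$ varies by at most $C_1\eta$ on every arc.

We claim that, for a sufficiently large constant $C_2$, every orbit following the arcs satisfies $|D|<C_2f$. As long as this holds we have $\eta=f(1+O(f))$, so (B4) keeps $v$ in $B$ and the construction can be continued.

Suppose the claim first fails at time $t_1$, say with $D(t_1)=C_2f(t_1)$. Since $\dot D=O(f^2)$, we have $t_1>t_0+1$ and $D>\frac12C_2f$ on $[t_1-1,t_1]$. Hence $D$ is positive at the midpoint of every arc met during this interval. For the corresponding returns, $\nu\operatorname{Re}p=-|\operatorname{Re}p|+O(\eta)$.

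Now sum (3.3) over these returns. The incomplete returns at the two ends contribute $O(\eta^4)$. By (B3),
$$Y(t_1)-Y(t_1-1)\le-\frac{f^2}{|\log f|}\Big(\frac{|A|c_1}4-O(\delta)\Big)\le-c_2\frac{f^2}{|\log f|},\qquad f=f(t_1).$$
Here $c_2>0$ once $\delta$ has been fixed small enough.

Over the same interval, $\log f+C_2f$ changes by at most $3c_0f^2/|\log f|$. If $c_0<c_2/3$, it follows that $D>C_2f$ at time $t_1-1$, contrary to the choice of $t_1$. The case $D(t_1)=-C_2f(t_1)$ is symmetric. This proves the claim.

The preimages of the arcs form a decreasing sequence of nonempty compact subsets of the first arc. A point in their intersection has an orbit with infinitely many returns, along which $|\log(\eta/f)|\le C_0f$. Since $f$ is bounded below on bounded intervals, (B1) and (3.3) show that $t\to\infty$ along this orbit. $\square$

## 4. Proof of Theorem 1.1

Let $B$ be a small compact neighbourhood of $K$ in $\mathcal F_m(\Omega)$ on which $\sigma\neq0$. Let $\mathcal E$ be defined by the second equation in (2.4). We check (B1)–(B4) for the system of Lemma 2.2, with constants independent of $E$.

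Condition (B1) follows from $\chi=\eta^2e^{-V/3}$.

Let $X$ be the $m$-vortex vector field. By antisymmetry of the Poisson bracket, $2\pi\dot{\mathcal H}$ is the derivative of $V$ along $X$ at fixed $(a,b)$. Hence
$$\frac d{dt}\log\eta=\frac\pi3\dot{\mathcal H}=3\eta^2\operatorname{Re}\big((X\sigma)\,q\big)+O(\eta^3).$$
So (B2) holds with $Y=\log\eta$ and $p=3X\sigma/\sigma$. Note that $|\sigma|\operatorname{Re}p=3X|\sigma|$.

Along an $m$-vortex solution in $K$, the function $|\sigma|$ is real analytic and, by (A2), not constant. Its total variation over a unit time interval is therefore positive. By compactness of $K$ it is uniformly positive. Since $\dot v=X(v)+O(\eta^2)$, condition (B3) holds if $B$ and $\eta$ are small enough.

Define $f$ by
$$f(t)^6=\tfrac2{27}\exp\big(2\pi(e(t)-E)\big).$$
Then $f\asymp\varepsilon$, and $|\dot f|\le c_0f^3/|\log f|$ if $c$ is small. On $\mathcal E$ we have $\mathcal H(v)-e=\frac3\pi\log(\eta/f)$.

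Given $t_0$, choose $v_0\in K$ with $\mathcal H(v_0)=e(t_0)$. As long as $|\log(\eta/f)|\le\sqrt f$, the value $\mathcal H(v)$ stays in a fixed compact subinterval of $(E_1,E_2)$. If $\Omega$ is bounded, (A1) implies that $v$ stays in $K$. If $\Omega=\mathbb R^2$, the quantities $\sum\Gamma^kv^k$ and $\sum\Gamma^k|v^k|^2+3P$ are conserved. Then a rescaling of $v$ by a factor $1+O(\varepsilon^2)$ lies in $\mathcal P$, and by (A1) it stays in $K$. In both cases (B4) holds and $\operatorname{dist}(v,K)=O(\varepsilon^2)$.

Proposition 3.1 now gives a solution on $[t_0,\infty)$ with the stated bounds. The mutual distances in the cluster are of order $\ell\asymp\varepsilon$, because $(\alpha,\beta)$ stays in a compact subset of $M$.

These bounds confine the solutions to a compact subset of $\mathcal F_N(\Omega)$ that does not depend on $t_0$. Letting $t_0\to-\infty$ along a subsequence yields a solution on $\mathbb R$. $\square$

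## 5. Proof of Theorem 1.3

Now $m=1$. We write $\rho=e^{-2\pi h}$, so that $2\pi\mathcal H=9\log\rho$. For points near $\Sigma$, let $d_\Sigma$ be the distance to $\Sigma$ and $s$ the arclength parameter of the nearest point of $\Sigma$. Let $\kappa(s)$ be the curvature of $\Sigma$, and put $\theta=\arg\nabla\rho$.

**Lemma 5.1.** *The function $\rho$ is smooth up to $\Sigma$, and $\rho=2d_\Sigma-\kappa d_\Sigma^2+O(d_\Sigma^3)$. In the variables $(s,\rho)$ and $\xi=\rho^{-1}e^{-i\theta}(a,b)\in\mathbb C^2$ we have $V=W(s,\rho,\xi)$, where $W$ is smooth for small $\rho\ge0$ and small $|\xi|$. The function $W(s,0,\xi)$ does not depend on $s$, and*
$$W=18\operatorname{Re}(\tilde\sigma\,\xi_1\xi_2)+O(|\xi|^3),\qquad\tilde\sigma(s,\rho)=1-\kappa(s)\rho+O(\rho^2).$$

*Proof.* Let $\Phi$ map the component of $\hat{\mathbb C}\setminus\Sigma$ containing $\Omega$ conformally onto the upper half-plane. We work near a point of $\Sigma$ where $\Phi$ is finite. There $\Phi$ is smooth up to $\Sigma$, and
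$$2\pi g(x,y)=-\log\big|\Phi(x)-\overline{\Phi(y)}\big|+\log\Big|\frac{\Phi(x)-\Phi(y)}{x-y}\Big|-R(x,y).\tag{5.1}$$
Here $R/2\pi$ is the difference of the Green's functions of the two domains. By elliptic regularity $R$ is smooth up to $\Sigma$ in both variables, and it vanishes if $x$ or $y$ lies on $\Sigma$. Hence
$$\rho=\rho^0\big(1+O(d_\Sigma^2)\big),\qquad\rho^0=\frac{2\operatorname{Im}\Phi}{|\Phi_z|}.$$
Liouville's equation $\rho^0\Delta\rho^0-|\nabla\rho^0|^2=-4$, together with $\Delta d_\Sigma=-\kappa+O(d_\Sigma)$, gives the expansion of $\rho$. It also follows that $|\rho_z|^2=1-\kappa\rho+O(\rho^2)$.

Write $z_j=v^1+\rho e^{i\theta}w_j$ with $w_j=\xi_1\omega^j+\xi_2\omega^{2j}$. The quotient $\big(\Phi(z_j)-\overline{\Phi(z_k)}\big)/\rho$ is smooth up to $\rho=0$, where it equals $i|\Phi_z|(1+w_j+\bar w_k)$. So, by (5.1), the function
$$V=2\pi\sum_{j,k}g(z_j,z_k)+9\log\rho$$
is smooth in $(s,\rho,\xi)$. At $\rho=0$ it equals $-\sum_{j,k}\log|1+w_j+\bar w_k|$, which does not depend on $s$.

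By (2.1) we have $\tilde\sigma=\rho^2e^{2i\theta}\sigma$, with $\sigma=4\pi\partial_x^2g$ on the diagonal. By (5.1), both $\sigma$ and $(\rho_z/\rho)^2$ equal
$$\frac{\Phi_z^2}{(\Phi-\bar\Phi)^2}-\frac{\Phi_{zz}}{\Phi-\bar\Phi}$$
up to functions that are smooth up to $\Sigma$. (The corresponding identity for simply connected domains appears in [16].) Since $\rho_ze^{i\theta}=|\rho_z|$, we conclude that $\tilde\sigma=|\rho_z|^2+O(\rho^2)$. $\square$

*Proof of Theorem 1.3.* **Step 1: the rescaled system.** We use a frame that turns with the boundary, and we measure the cluster in units of $\rho$. Thus we put
$$(a,b)=e^{i\theta}\ell\,(\alpha,\beta),\qquad\ell=\rho\,\eta\,e^{-W/6},\qquad\eta^6=\tfrac2{27}e^{-2\pi E}\rho^3 .\tag{5.2}$$
By (2.1), this expresses $H=E$. The equation $\xi=\eta e^{-W/6}(\alpha,\beta)$ determines $\xi$ as a smooth function of $(\alpha,\beta,s,\rho,\eta)$, up to $\rho=0$ and $\eta=0$. The slow variables are $(s,\rho)\in B=\Sigma\times[0,\rho_0]$, and $\mathcal E$ is given by the last equation in (5.2).

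Let $\{\cdot,\cdot\}$ be the Poisson bracket in the variable $v^1$, which is one half of the Jacobian determinant. Put $j_1=\{\rho,s\}$ and $j_2=\{\rho,\theta\}$. Both are smooth up to $\Sigma$, and $|j_1|=1$ on $\Sigma$. At fixed $(a,b)$, equation (2.2) gives
$$d(2\pi H)=\big(9+\xi\cdot\nabla_\xi W-\rho W_\rho\big)\frac{d\rho}\rho-W_s\,ds-\dot P\,d\theta .$$
Consequently
$$\dot\rho=-j_1W_s-j_2\dot P,\qquad\rho\dot s=-9j_1+O(\eta^2),\qquad\dot P=O(\eta^2).\tag{5.3}$$
All right-hand sides are smooth up to $\rho=0$.

In the fast time $d\tau=dt/\ell^2$, the derivatives $s'$, $\rho'$ and $\theta'$ are smooth and $O(\eta^2)$, and
$$(\log\rho)'=2(\log\eta)'=O(\eta^4).$$
Moreover $\ell\partial_{\bar a}V$ and $\ell\partial_{\bar b}V$ are $\ell/\rho$ times first derivatives of $W$, and hence $O(\eta^2)$. The proof of Lemma 2.2 therefore applies. It gives a system of the form (2.5), with $\tilde\sigma$ in place of $\sigma$ and $\chi=\ell^2$. Condition (B1) holds.

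**Step 2: the drift.** By Lemma 5.1, $W_s/\rho$ is smooth and
$$W_s=18\eta^2\operatorname{Re}(\tilde\sigma_sq)+O(\rho\eta^3).$$
The term $j_2\dot P$ in (5.3) is larger than $W_s$. It is almost a total derivative, and we remove it by setting
$$P_0=\rho^2\eta^2,\qquad Y=\log\eta+\tfrac12\log\Big(1+j_2\frac{P-P_0}\rho\Big).$$
On $\mathcal E$, the function $Y$ equals $\frac12\log\big(\rho+j_2(P-P_0)\big)$ plus a constant.

If $|I-1|\le\eta^{3/2}$, then $P-P_0=P_0(Ie^{-W/3}-1)=O(\rho^2\eta^{7/2})$. By (5.3) we also have $\frac d{dt}j_2=O(1/\rho)$ and $\dot P_0=3P_0\dot\rho/\rho=O(\rho\eta^4)$. Therefore
$$\frac d{dt}\big(\rho+j_2(P-P_0)\big)=-j_1W_s+O(\rho\eta^{7/2}).$$
This proves (B2) with
$$p=-\frac{9j_1\tilde\sigma_s}{\rho\,\tilde\sigma}=9j_1\frac{d\kappa}{ds}+O(\rho).$$

By (5.3), during a unit time interval $s$ runs many times around $\Sigma$ with almost constant speed, provided $\rho_0$ and $\eta$ are small. Since $\Sigma$ is not a circle, the mean value of $|d\kappa/ds|$ is positive. So (B3) holds for small $\rho_0$. None of the constants depends on $E$.

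**Step 3: conclusion.** Let $f(t)$ be the value of $\eta$ that corresponds in (5.2) to $\rho=2d(t)$. This is a fixed multiple of $\varepsilon(t)$. For small $c$, the function $f$ satisfies the hypotheses of Proposition 3.1. Condition (B4) holds because $\rho=2d\,(\eta/f)^2\le3c\le\rho_0$.

We obtain a solution on $[t_0,\infty)$ with $\rho=2d\,(1+O(\varepsilon))$ and $\ell\asymp\varepsilon d$. Together with Lemma 5.1, this gives the stated bounds. On each bounded time interval they confine the solution to a compact subset of $\mathcal F_3(\Omega)$. So we may let $t_0\to-\infty$ as in Section 4. $\square$

*Proof of Corollary 1.4.* If $\Omega$ is not a disc, then $\partial\Omega$ is not a circle. Fix $E$.

For part 1 take
$$d(t)=b_1\frac{\log\langle t\rangle}{\langle t\rangle},\qquad\langle t\rangle=(t_1^2+t^2)^{1/2}.$$
If first $b_1$ and then $t_1$ are chosen large, then $|\log\varepsilon|\le\log\langle t\rangle$ and the hypotheses of Theorem 1.3 hold. For part 2, let $d$ move slowly back and forth between a small fixed value and values tending to zero.

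In a disc centered at the origin, $\sum|z_j|^2$ is conserved. This gives the last assertion. $\square$

## 6. An explicit example

We prove Corollary 1.2 by applying Theorem 1.1 with $\Omega=\mathbb R^2$, $m=3$ and strengths $(3,1,1)$. Put
$$u_1=v^2-v^3,\qquad u_2=\tfrac12(v^2+v^3)-v^1,\qquad\zeta=\frac{u_1^2}{4u_2^2}.$$
Then $\mathcal R=2|\zeta|^{1/2}$. On $\mathcal P$ we have $\frac12|u_1|^2+\frac65|u_2|^2=1$. Up to positive constant factors,
$$e^{-2\pi\mathcal H}=Q(\zeta):=\frac{|\zeta|\,|1-\zeta|^6}{(|\zeta|+\frac35)^7},\qquad|S|=\frac{|1+\zeta|\,(1+\frac53|\zeta|)}{|1-\zeta|^2}.$$

For $0<|\zeta|<\frac1{17}$, the radial derivative of $\log Q$ is at least
$$\frac1{|\zeta|}-\frac6{1-|\zeta|}-\frac7{|\zeta|+\frac35}=\frac{3(1-17|\zeta|)}{5|\zeta|(1-|\zeta|)(|\zeta|+\frac35)}>0 .$$
On each circle $|\zeta|=\text{const}$, the minimum of $Q$ is attained on the positive axis. Hence, for each $\zeta_+\in(0,\frac1{17})$, the part of the level set $\{Q=Q(\zeta_+)\}$ in the disc $|\zeta|<\frac1{17}$ is a regular star-shaped curve, and $\zeta_+$ is its point of largest modulus. Each corresponding three-vortex solution runs periodically through this curve. The set $K$ of all configurations in $\mathcal P$ belonging to a compact interval of values $\zeta_+$ satisfies (A1).

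The strain does not vanish on $K$. At $\zeta_+$, the above expression for $|S|$ is larger than $1$. At the point $\zeta=-x$ where the curve meets the negative axis, it equals
$$\frac{(1-x)(1+\frac53x)}{(1+x)^2}<1 .$$
Thus (A2) holds.

Finally, let $e(t)$ alternate forever between a level with $2\sqrt{\zeta_+}<\delta$ and a level with $\frac1{25}<\zeta_+<\frac1{17}$. Let it rest at the second level for at least one period of the three-vortex motion each time. Since $\dot v=X(v)+O(\varepsilon^2)$, for large $E$ the solution given by Theorem 1.1 has $\liminf\mathcal R<\delta$ and $\limsup\mathcal R>\frac25$ in both time directions. $\square$
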